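# Rigidity of the disc for magnetic and inverse magnetic billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study magnetic and inverse magnetic billiards in a convex table with analytic boundary. Suppose that an arbitrarily thin neighbourhood of one boundary circle of the phase cylinder is continuously foliated by invariant curves. If the table is algebraic, we prove that it is a disc, whatever the field strength. In particular, no noncircular ellipse is integrable in any nonzero field. For an arbitrary analytic table other than a disc, we prove that such a foliation exists for at most countably many field strengths. Thus the disc is the only analytic table that is integrable over a range of energies.

## 1. Introduction

A *table* is a bounded convex plane domain Ω whose boundary is real analytic and has positive curvature. Let ρ(φ) be its radius of curvature as a function of the angle φ of the outer normal. The table is *algebraic* if its boundary lies in the zero set of a nonzero polynomial.

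Fix a Larmor radius μ>0, which is proportional to speed divided by field strength. We consider two systems.

* In the **magnetic billiard** [RB, BK], a particle moves counterclockwise along circles of radius μ inside Ω and reflects elastically.
* In the **inverse magnetic billiard** [VTCP, Ga], it moves along straight lines inside Ω and counterclockwise along circles of radius μ outside. It crosses the boundary without changing velocity.

Both are integrable in a disc. The basic question is whether any other table is integrable. For magnetic billiards, Bialy and Mironov [BM] conjectured that none is, whether in the algebraic sense or in a broader one.

### Previous results

Robnik and Berry [RB] observed chaos numerically in magnetic ellipses. Berglund and Kunz [BK] constructed Cantor families of invariant curves near the boundary. Gasiorek [Ga] did the same for inverse magnetic billiards and studied ellipses numerically. I know of no rigidity theorem for the inverse system. For the magnetic billiard there are two kinds.

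* **Foliations of the whole phase cylinder.** Bialy [B1] proved that in a weak field these exist only for discs. He listed the strong-field case as open in 2026 [B2].
* **Integrals polynomial in the velocity.** Bialy and Mironov [BM], and Bialy, Mironov and Shalom [BMS], showed that such an integral forces the boundary to be algebraic. They also showed that a noncircular table has one for at most finitely many field strengths. Ellipses have none [BM]. Bhandari [Bh] treats polynomial rigidity in strong fields.

For other recent work see [B3]. I have not been able to consult the full texts of [Bh] and [B3].

For zero field, the preprints [O1, O2] prove that a foliation near the boundary forces an ellipse. We do not use that theorem.

### Results

The phase cylinder has two boundary circles, consisting of tangent velocities. Label one by the *signed radius* r=μ if the Larmor centre lies on the same side of the tangent line as Ω. Label the other by r=−μ.

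Call r≠0 *admissible* if r∉[ρ_min, ρ_max]. The return map T is then analytic near the corresponding circle. These are the three cases of the KAM theorems in [BK, Ga]. The value r=−μ is always admissible, so our results apply in weak, intermediate and strong fields.

A periodic orbit is *essential* if, for some period n, its points are isolated fixed points of Tⁿ with nonzero index.

**Theorem A.** *For either billiard, any table and any admissible r, the following properties of the boundary circle labelled r are equivalent.*

1. *A one-sided neighbourhood of it lies in an open annulus that is homeomorphic to S¹×(0,1) in such a way that every circle S¹×{b} is invariant.*
2. *There is a nonconstant real-analytic first integral near one of its points.*
3. *Some neighbourhood of it contains no essential periodic orbit.*
4. *Near it, T is analytically conjugate to the shear S(x,y)=(x+y,y).*

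When these hold, we say that the billiard is *integrable at r*.

**Theorem B.** *If the magnetic or inverse magnetic billiard in an algebraic table is integrable at one admissible r, then the table is a disc.*

**Theorem C.** *Let Ω be any table other than a disc. For either billiard, the set of admissible r at which it is integrable is at most countable. This set contains no value taken by an analytic continuation of ρ to complex φ.*

**Corollary D.** *Let Ω be a bounded convex domain with C³ boundary of positive curvature, and let μ>0. If a nonconstant rational function of the Larmor centre is a first integral of either billiard, then Ω is a disc.*

The papers [BM, BMS] reduce polynomial integrals to polynomials in the Larmor centre, so Corollary D removes their exceptional field strengths. Theorem B replaces the polynomial integral by a merely continuous foliation of an arbitrarily thin collar. Theorems B and C answer Bialy's strong-field question for all algebraic tables, and for each analytic table outside a countable set of fields.

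Two cases of the full conjecture are **not** settled here: the countable exceptional set for transcendental tables, and foliations for non-analytic boundaries.

### Method

Along the boundary circle, T is the time-one map of a formal vector field, its *generator*. Integrability makes the generator converge (§4). Convergence at one point spreads over the whole regular part of the complexified boundary (§3). We may therefore test it at a singular point of our choice, and we choose a point where ρ=r. There a blow-up of T is an outer billiard about a monomial curve. A monodromy argument proves divergence unless that curve is a parabola (§5). For the parabola, the first correction proves divergence (§6).

Describing a billiard by two involutions goes back to Melrose [Me]. The iteration in §4 is Moser's. The idea of feeding it values and first derivatives at resonances comes from [O1, O2], and continuation of periodic curves in a parameter appears in [AMS, FS]. Complex singularities and monomial models were used for polynomial and rational integrals in [BM, Gl].

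## 2. The maps near the boundary

Put n_φ=(cos φ, sin φ) and τ_φ=(−sin φ, cos φ). Parametrize the boundary so that γ′(φ)=ρ(φ)τ_φ. Near the circle labelled r, write the velocity at γ(φ) as sign(r)τ_{φ+θ}, with θ small. Its Larmor centre is

$$c(\varphi,\theta)=\gamma(\varphi)-r\,n_{\varphi+\theta}.$$

Let B_r be the involution that exchanges the two nearby intersections of a Larmor circle with γ. Thus c∘B_r=c. To compute it, write

$$\gamma(\varphi+d)-\gamma(\varphi)=d\,L\,\tau_{\varphi+dM},$$

where L and M are analytic in (φ,d), with L=ρ and M=1/2 at d=0. Then

$$B_r(\varphi,\theta)=(\varphi+d,\ (2M-1)d-\theta),\qquad dL=2r\sin(dM-\theta).$$

For ρ≠r the implicit function theorem gives d=−2rθ/(ρ−r)+O(θ²). The solution is analytic in r, including at r=0 and r=∞. The involution B₀(φ,θ)=(φ,−θ) is elastic reflection, and B_∞ exchanges the two ends of a straight chord.

For admissible r, a tangent Larmor circle meets ∂Ω only at the point of tangency. This follows from convexity if r<0 and from Blaschke's rolling theorem if r>0. Hence the return map near θ=0 is

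$$T=B_r\circ J,\qquad J=\begin{cases}B_0&\text{(magnetic)},\\ B_\infty&\text{(inverse magnetic)}.\end{cases}$$

The physical phase space is one side of θ=0. The involution J exchanges the two sides and conjugates T to T⁻¹. We have

$$T(\varphi,\theta)=(\varphi+a\theta+O(\theta^2),\ \theta+O(\theta^2)),\qquad a=\frac{2r}{\rho-r}\ \text{ or }\ \frac{2\rho}{\rho-r},\tag{2.1}$$

respectively. Since det Dc=−rρ sin θ, every B_r preserves the form ρ sin θ dφ∧dθ. By continuity this includes r=0 and r=∞.

These constructions continue holomorphically to complex points where ρ is holomorphic in φ and ρ≠0,r. We call such points *regular*.

## 3. The generator and its convergence

Let Γ be a Riemann surface. Let T be a holomorphic map germ along Γ×{0}⊂Γ×ℂ which in local coordinates has the form

$$T(x,y)=(x+a(x)y+O(y^2),\ y+b(x)y^2+O(y^3)).\tag{3.1}$$

Consider formal power series in y with coefficients holomorphic in x, and put T\*h=h∘T. The operator T\*−1 raises the order in y. Therefore

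$$V=\log T^*=\sum_{n\ge1}\frac{(-1)^{n-1}}n\,(T^*-1)^n$$

is well defined. As the logarithm of an automorphism it is a derivation, that is, a formal vector field. We call it the *generator*. It does not depend on coordinates, it is T-invariant, and its coefficients are holomorphic on all of Γ.

We say that V *converges at* x₀ if it is the Taylor series of a holomorphic vector field near (x₀,0). Then T is locally the time-one map of that field.

Where a≠0, choose a nonvanishing solution k of ak′+bk=0. In the coordinates ∫(k/a)dx and k(x)y, the map becomes

$$T(x,y)=(x+y+O(y^2),\ y+O(y^3)).\tag{3.2}$$

**Proposition 1.** *Suppose that Γ is connected and a has no zeros. If V converges at one point, it converges at every point.*

*Proof.* The set of points of convergence is open. We show that it is closed. Use coordinates (3.2) near a limit point, and choose a point of convergence very close to it. Translate x, and multiply x and y by the same constant. We may then assume that the point of convergence is x=0, the limit point is x=1, and (3.2) holds for |x|≤3.

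Choose η<1/2 such that V is holomorphic and T-invariant for |x|<2η and small y. Let G be the (η/2)-neighbourhood of [0,1].

Fix a small **real** y>0. For x∈G, the integers n≥0 with |x−ny|<η form a nonempty interval. They satisfy n≤2/y, so iteration of (3.2) gives

$$T^{-n}(x,y)=(x-ny+O(y),\ y+O(y^2)).$$

These points lie in the domain of V. By invariance, the vector DTⁿ·V(T⁻ⁿ(x,y)) is the same for all n in the interval. It defines a holomorphic extension of V(·,y) to G.

Let ζ be a Riemann map of G onto the unit disc with ζ(0)=0. Expand either component of V as Σc_n(y)ζⁿ. For a small δ>0, the functions u_n=n⁻¹log|c_n| are subharmonic on |y|≤δ and bounded above by a common constant C>0. The extension just constructed shows that limsup u_n≤0 on (0,δ].

Let ω(y) be the harmonic measure of the circle |y|=δ in the disc slit along [0,δ]. Subharmonicity and Fatou's lemma give limsup u_n(y)≤Cω(y). Moreover ω(y)→0 as y→0. So for every κ>0 we have limsup u_n≤κ on some disc about 0; at the centre this follows from the submean inequality.

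By Hartogs' lemma [H, Theorem 1.6.13], u_n≤2κ uniformly on a smaller disc for all large n. Choose κ with e^{2κ}|ζ(1)|<1. Then V extends holomorphically to a connected product domain containing (0,0) and (1,0). By the identity theorem, its Taylor coefficients in y are those of the generator. ∎

**Lemma 2.** *In the setting of Proposition 1, suppose that T preserves a holomorphic form y m(x,y)dx∧dy with m≠0. If T has a nonconstant holomorphic first integral F near a point of y=0, then V converges.*

*Proof.* The first-order term of F∘T=F shows that F(x,0) is constant. Write F−F(x,0)=y^k h with h(x,0)≢0, and move to a point where h≠0. Then y h^{1/k} is an invariant coordinate, which we rename y.

Replacing x by a primitive in x of the new density m makes the invariant form y dx∧dy. Hence T(x,y)=(x+ω(y),y) with ω(0)=0, and V=ω(y)∂_x. Now apply Proposition 1. ∎

## 4. From periodic orbits to an analytic conjugacy

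**Proposition 3.** *Let T_ν, with ν in a compact interval I, be a real-analytic family of maps (3.1) near the circle y=0 in (ℝ/2πℤ)×ℝ, with a≠0. Assume that they preserve a real-analytic family of forms y m_ν(x,y)dx∧dy with m_ν≠0.*

*Suppose there is δ₀>0 such that, for infinitely many ν, no essential periodic orbit lies in 0<|y|<δ₀. Then every T_ν is conjugate to S near the circle, by a real-analytic diffeomorphism preserving the circle.*

A single map is the case of a constant family.

*Proof.* Every step below is real on real points and analytic in ν, with estimates uniform for ν∈I. We omit ν from the notation.

Write the invariant form as w dx∧dy and put W=∫₀^y w dy. The form T\*(W dx)−W dx is closed and vanishes on the fixed circle. So for real or complex loops C,

$$\oint_{T(C)}W\,dx=\oint_C W\,dx.\tag{4.1}$$

**Step 1: normalization to finite order.** Put m₀=m(x,0). Invariance of the form gives 3bm₀+(am₀)′=0. So we may take k to be a constant multiple of (am₀)^{1/3}, and obtain (3.2) globally with x of period 2π. In these coordinates m₀ is constant, and we normalize it to 1.

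Suppose that, for some n≥2,

$$T=(x+y+f(x)y^n+O(y^{n+1}),\ y+g(x)y^{n+1}+O(y^{n+2})).$$

Applying (4.1) to circles y=const shows that g has mean zero. Hence β′=−g and α′=β−f have periodic solutions. The coordinates x+αy^{n−1} and y+βyⁿ raise n by one. So for any fixed ℓ we can arrange T=S+O(y^ℓ) and w=y+O(y²).

**Step 2: the iterative step.** Define complex domains

$$E_s=\{|\operatorname{Im}x|<2s,\ |y|<s\},\qquad D_s=E_s\cap S^{-1}E_s.$$

Let δ be small and δ/2+6η≤s≤δ. Assume that:

* T=S+(f,g) is holomorphic on D_s, with |f|,|g|≤ε, f=O(y) and g=O(y²);
* w is holomorphic on E_s, satisfies |w−y|≤δ/8, and has no real zeros off y=0.

Put K=⌈η⁻¹log(1/ε)⌉. Write X≲Y if |X|≤K^C Y for an absolute constant C. Assume ε<1/e and εK^{C₀}≤1 for a sufficiently large absolute C₀.

In Steps 3–5 we construct a map Ψ preserving y=0 such that

$$\Psi-\mathrm{id}\lesssim\varepsilon\ \text{ on }E_{s-3\eta},\qquad \Psi T\Psi^{-1}-S\lesssim\varepsilon^2\ \text{ on }D_{s-6\eta}.\tag{4.2}$$

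Put e_k(y)=e^{iky}−1 and χ_k(y)=max(1,|e^{iky}|). Shifting the contour bounds the Fourier coefficients in x:

$$|f_k(y)|,\ |g_k(y)|\le\varepsilon e^{-2s|k|}\chi_k(y).$$

On D_{s′} we have |e^{ikx}|χ_k(y)≤e^{2s′|k|}. Therefore the modes |k|>K contribute ≲ε² on D_{s−η}.

**Step 3: resonances.** Let 1≤|k|≤K, and let y₀ be a zero of e_k with |y₀|<s−η. We claim that

$$|g_k(y_0)|+|g_k'(y_0)+ikf_k(y_0)|\lesssim\varepsilon^2e^{-2(s-\eta)|k|}.\tag{4.3}$$

For y₀=0 the left side vanishes. Otherwise put n=|k|, and consider the box |Im x|<2s−η, |y−y₀|<η/(10K). It does not meet y=0.

Orbits starting in the box stay within ≲ε of the orbits of S for n steps. The points at which T is applied are at distance at least a fixed multiple of η from ∂D_s. Cauchy estimates give

$$T^n(x,y)=(x+ny+\mathcal F,\ y+\mathcal G),\qquad \mathcal F\lesssim\varepsilon,\qquad \mathcal G-\sum_{j<n}g(x+jy,y)\lesssim\varepsilon^2.$$

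The equation n(y−y₀)+𝓕=0 has a unique solution y=Y(x) in the box. It is holomorphic, periodic and real for real x, and Y−y₀≲ε. Since ny₀∈2πℤ, the map Tⁿ sends (x,Y(x)) to (x,Y(x)+h(x)), where h(x)=𝓖(x,Y(x)).

Suppose h≢0. By (4.1), h changes sign on the real circle, and by analyticity it does so at an isolated zero. Near the corresponding point, the displacement of Tⁿ has the form

$$\big((y-Y(x))\cdot(\text{positive function}),\ \ h(x)+O(y-Y(x))\big).$$

So this point is an isolated fixed point of index ±1. That is excluded for infinitely many ν. Thus h≡0 for these ν, and by analyticity for all ν∈I.

The curve y=Y(x) is therefore fixed pointwise by Tⁿ. Since w≠0 at its real points, det DTⁿ=1 along the whole curve. Also det DT−1−(f_x+g_y−g_x)≲ε². Hence, for |Im x|<2s−η,

$$\sum_{j<n}g(x+jy_0,y_0)\lesssim\varepsilon^2,\qquad \sum_{j<n}(f_x+g_y-g_x)(x+jy_0,y_0)\lesssim\varepsilon^2.$$

Taking k-th Fourier coefficients proves (4.3).

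**Step 4: division.** Suppose u is holomorphic on |y|<s′, with |u|≤Aχ_k there and |u(y_j)|≤A′ at the zeros y_j of e_k in that disc. Set

$$u^\flat(y)=\sum_ju(y_j)\int_0^1e^{ikt(y-y_j)}\,dt.$$

Then u^♭(y_j)=u(y_j), and both u^♭ and its derivative are ≲A′χ_k. The quotient (u−u^♭)/e_k is holomorphic, and it is ≲A+A′ on |y|<s′−η. Indeed, χ_k/e_k≲1 outside the disjoint discs of radius η/(2K) about the zeros of e_k, and inside them the maximum principle applies.

For 1≤|k|≤K, use this on |y|<s−η to define

$$\beta_k=-(g_k-g_k^\flat)/e_k.$$

At each zero y_j,

$$\beta_k-f_k=-\big(g_k'+ikf_k-(g_k^\flat)'\big)/(ik),$$

which satisfies the bound in (4.3). A second division, on |y|<s−2η, defines

$$\alpha_k=\big(\beta_k-f_k-(\beta_k-f_k)^\flat\big)/e_k.$$

Put α₀=0 and β₀=f₀. Let α and β be the Fourier sums over |k|≤K. Then α,β≲ε on E_{s−3η}, and on D_{s−3η}

$$f+\alpha\circ S-\alpha-\beta\lesssim\varepsilon^2,\qquad g-g_0+\beta\circ S-\beta\lesssim\varepsilon^2.\tag{4.4}$$

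Since f_k(0)=0, we have β(x,0)≲ε². Subtracting β(x,0) from β preserves these estimates. Then Ψ=id+(α,β) preserves y=0.

**Step 5: the mean.** The inverse of Ψ is defined on E_{s−4η}. By (4.4) and Cauchy estimates,

$$\Psi T\Psi^{-1}-S-(0,g_0(y))\lesssim\varepsilon^2\quad\text{on }D_{s-5\eta}.$$

The new density w̃ differs from w by ≲ε, so |w̃−y|≤δ/4. Apply (4.1) to the loop with x real and y fixed, where |y|=s−6η. This gives

$$g_0(y)\int_0^{2\pi}\tilde w(x,y)\,dx\lesssim\varepsilon^2.$$

The mean of w̃ has modulus at least δ/4≥1/K. So g₀≲ε² on this circle, and inside it by the maximum principle. This proves (4.2). The conditions f=O(y) and g=O(y²) persist because Ψ preserves y=0.

**Step 6: convergence.** Take

$$s_0=\delta,\qquad \eta_j=2^{-j}\delta/24,\qquad s_{j+1}=s_j-6\eta_j,\qquad \varepsilon_j=\delta^{(\ell-1)(3/2)^j}.$$

Then s_j decreases to δ/2, and K_j≤C_ℓ3^jδ⁻². Given an absolute constant C, choose ℓ large and then δ small so that K_j^Cε_j^{1/2}≤1 for every j.

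By Step 1 the initial error is at most ε₀. By (4.2) the j-th error is at most ε_j. The maps Ψ_j−id, their first derivatives on E_{s_j−4η_j}, and the changes in w are bounded by ε_j^{1/2}. The sum of these bounds is O(δ²), so the assumption on w persists.

The compositions Ψ₀⁻¹∘⋯∘Ψ_j⁻¹ converge on E_{δ/2} to a map Θ that is C¹-close to the identity. It satisfies TΘ=ΘS on D_{δ/2}. ∎

### Proof of Theorem A

Clearly (4) implies (1) and (2).

Assume (1). In foliation coordinates the displacement of Tⁿ has zero second component. So every isolated fixed point has index zero, which gives (3).

Assume (2). By Lemma 2, T is the time-one map of an analytic vector field near the whole circle. By (2.1), this field has no zeros near the circle except on it. Its flow commutes with T, so no nearby periodic point is isolated. This gives (3).

Assume (3). Since J conjugates T to T⁻¹, and inversion preserves the index, (3) holds on both sides of θ=0. Proposition 3 gives (4). ∎

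## 5. A parabolic germ that does not embed in a flow

Let p and q be integers with q>|p|>0, and put

$$R(\lambda)=(1+p\lambda)^q(1+q\lambda)^{-p},\qquad \frac{R'}R=\frac{pq(q-p)\lambda}{(1+p\lambda)(1+q\lambda)}.$$

We have R(∞)=∞. The equation R=1 has a double root at 0, and **all its other roots are simple**.

Let λ↦λ\* be the nontrivial local involution at 0 with R(λ\*)=R(λ). Put

$$f(\lambda)=(-\lambda)^*=\lambda+\tfrac23(p+q)\lambda^2+\cdots.$$

This is the outer billiard about the curve (ξ^p,ξ^q), taken modulo the scaling of ξ.

**Proposition 4.** *If the generator of f converges, then q=2p.*

*Proof.* Let v(λ)∂_λ be the generator. The map λ↦−λ conjugates f to f⁻¹, so v is even. Hence dλ/v has an odd meromorphic primitive X with a simple pole, and X∘f=X+1. The inverse function Λ(X) is odd and holomorphic near ∞, and

$$\Lambda(X)\sim\frac{c_0}X,\qquad c_0=-\frac3{2(p+q)},\qquad R(\Lambda(X))=R(-\Lambda(X-1)).\tag{5.1}$$

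Put ι(X)=1−X. By (5.1), the function Q=R∘Λ satisfies Q∘ι=Q.

Call two functions holomorphic near ∞ *linked* if a germ of one continues meromorphically to a germ of the other along a path in ℂ. This is an equivalence relation, and it is preserved by composition with ι.

**Claim 1: Λ and Λ∘ι are not linked.**

The germ f is algebraic. So for each n≥1 there is an irreducible polynomial P_n, unique up to a scalar, with P_n(λ,fⁿ(λ))=0. Choose L so that Λ and Λ∘ι are holomorphic on |X|>L. Then

$$P_n(\Lambda(X),\Lambda(X+n))=0$$

on the connected set where |X|>L and |X+n|>L.

Suppose that a path links Λ to Λ∘ι. For all large n we have |X+n|>L along this path. Continuing the identity along it therefore changes only the first argument, and gives

$$P_n(-\Lambda(X-1),\Lambda(X+n))=0.$$

That is, P_n(−λ,f^{n+1}(λ))=0. So P_{n+1}(λ,λ′) is proportional to P_n(−λ,λ′), and P_{n+2} is proportional to P_n, for all large n. One nonzero polynomial then vanishes on the graphs of all the germs f^{n+2j}, j≥0. These germs are distinct, so this is impossible.

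**Claim 2: Λ is rational.**

Otherwise there is a largest half-plane Re X<h to which Λ extends meromorphically from the far left. The function Q(X)=R(−Λ(X−1)) is then meromorphic on Re X<h+1. Over this larger half-plane, the roots of R(λ)=Q(X) form a finite branched covering.

If the root Λ had trivial monodromy, it would extend meromorphically to the larger half-plane. So it continues to a different root Λ₂, which we take at a base point far to the left.

Near X=∞ we have Q→1. The two roots that tend to 0 are Λ and Λ∘ι. Every other root tends to a simple root of R=1. It is therefore a holomorphic function of Q, and so it is invariant under ι.

By Claim 1, Λ₂≠Λ∘ι. Hence Λ₂=Λ₂∘ι. But then Λ₂ is linked both to Λ and to Λ∘ι, which again contradicts Claim 1.

**Conclusion.** If p<0, then R is a polynomial. By (5.1), the nonempty finite set of poles of Λ is invariant under translation by 1. This is impossible.

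So p>0, and the only zero of R is −1/p. By (5.1), the solutions of Λ=−1/p are the solutions of Λ=1/p translated by 1, counted with multiplicity.

Let n=deg Λ, and write Λ=(c₀X^{n−1}+⋯)/(Xⁿ+bX^{n−1}+⋯). For t≠0, the solutions of Λ=t have sum c₀/t−b. Therefore −pc₀=pc₀+n, which gives

$$n=\frac{3p}{p+q}<\frac32.$$

So n=1 and q=2p. ∎

## 6. Divergence at a complex point where ρ=r

**Proposition 5.** *Let r≠0 be real. Let γ be a real-analytic arc on which ρ is finite, nonconstant, and different from 0 and r. Suppose that either*

1. *an analytic continuation of ρ(φ) takes the value r, or*
2. *γ is algebraic.*

*Then, for both choices of J, the generator of T=B_r∘J diverges at every point of the arc.*

*Proof.* Suppose that the generator converges at some point.

**Step 1: the singular point.** Use the isotropic coordinates z=x₁+ix₂ and w=x₁−ix₂ on ℂ². Put u=e^{iφ}. In the order (z,w), we have n_φ=(u,u⁻¹) and τ_φ=(iu,−iu⁻¹). Along γ,

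$$u^2=-dz/dw,\qquad \rho=dz/du.$$

In case 1, let Γ be the Riemann surface of ρ(φ). In case 2, let Γ be the compact Riemann surface of the function field ℂ(z,w,u). There ρ is a nonconstant meromorphic function. So in both cases ρ=r at some point o∈Γ.

The regular points form the complement of a discrete subset of Γ, which is connected. By (2.1) and Proposition 1, the generator converges at all of them. In particular it converges on a punctured neighbourhood of o.

Put ρ̂=ρ−r and σ=γ−rn, so that dσ=ρ̂τ dφ. If u(o)=∞, exchange z and w and change the signs of φ and θ; this makes u(o)=0. We can then choose a local parameter ξ at o such that, for some N≥1, either

* **(a)** φ=φ₀+ξ^N, or
* **(b)** u=ξ^N, which occurs only in the algebraic case.

Let m≥1 be the order of ρ̂ in ξ, and put D=ξ d/dξ.

In (a), use the basis τ_{φ₀}, n_{φ₀}, in which τ_φ=(cos ξ^N, −sin ξ^N). The components of Dσ have orders

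$$p=m+N,\qquad q=m+2N.$$

In (b), the w- and z-components of Dσ have orders

$$p=m-N,\qquad q=m+N.$$

Here p≠0, because σ is meromorphic and D of a Laurent series has no constant term.

Thus q>|p|>0 in both cases. The equality q=2p holds only in (b) with m=3N. After translating and rescaling the two components, σ=(ξ^p(1+O(ξ)), ξ^q(1+O(ξ))).

**Step 2: the blow-up.** Introduce a coordinate λ by

$$\theta=-\lambda\,\hat\rho\,(D\varphi)/r,\qquad\text{so that}\qquad -r\theta\,\tau_\varphi=\lambda D\sigma.$$

We show that T is holomorphic in (ξ,λ) near (0,0).

We have c=σ−rθ∫₀¹τ_{φ+sθ}ds. In both (a) and (b), each component of τ_{φ+sθ} is the corresponding component of τ_φ times a holomorphic factor 1+O(ξ). Hence

$$c=(\xi^pC_1,\ \xi^qC_2),\qquad C_1=1+p\lambda+O(\xi),\qquad C_2=1+q\lambda+O(\xi),$$

with C₁ and C₂ holomorphic. Consider the holomorphic germ

$$\tilde c=(\xi C_1^{1/p},\ C_1^qC_2^{-p}).$$

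Its first component and λ form a coordinate system. On ξ=0 its second component is R(λ), which has a nondegenerate critical point at 0. By the Morse lemma with a parameter, c̃ is a fold. Its deck involution is holomorphic, preserves ξ=0, and acts there by λ↦λ\*.

For ξ≠0, the map c=(c̃₁^p, c̃₁^q c̃₂^{−1/p}) differs from c̃ by a local biholomorphism. So the fold curve is λ=0, and the deck involution extends B_r.

Next consider J. If J=B₀, it is (ξ,λ)↦(ξ,−λ). If J=B_∞, then J(φ,θ)=(φ+kθ,(1−k)θ), where the chord condition reads

$$\int_0^1\rho(\varphi+sk\theta)\,\frac{\sin(\theta(sk-1))}{\theta}\,ds=0.\tag{6.1}$$

The point φ+skθ has local parameter ξ(1+O(ξ)), holomorphic in (ξ,λ,k). So (6.1) is holomorphic in these variables. At ξ=0 it reduces to r(k/2−1)=0. Thus k=2+O(ξ) is holomorphic, and

$$J(\xi,\lambda)=\big(\xi(1+O(\xi)),\ -\lambda(1+O(\xi))\big).$$

It follows that

$$T(\xi,\lambda)=(\xi\,U(\xi,\lambda),\ f(\lambda)+O(\xi)),$$

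with U holomorphic and f as in §5. This map has the form (3.1) for ξ≠0, and hence also at ξ=0.

The coefficients of its generator V, as a series in λ, are therefore holomorphic on a disc |ξ|≤ξ₀. Since V converges at each point of the circle |ξ|=ξ₀, they have a uniform exponential bound on that circle. The maximum principle extends the bound to the disc. So **V is holomorphic near (0,0)**.

The restriction of V to ξ=0 is the generator of f. Proposition 4 gives q=2p. We are thus in case (b), with

$$p=2N,\qquad q=4N,\qquad \hat\rho=Cu^3(1+O(\xi)),\quad C\ne0,\qquad \theta=iN\lambda\hat\rho/r.$$

**Step 3: an approximate integral.** Return to the unscaled coordinates z,w, translated so that σ(o)=0. To leading order, σ_z=Cu⁴/4 and σ_w=−Cu²/2. Put

$$F(z,w)=(w+\kappa z)^2-Cz.$$

Then either F(σ)≡0, in which case we set b=∞, or

$$F(\sigma)=Au^b(1+O(\xi)),\qquad A\ne0,\quad b>4,\quad Nb\in\mathbb Z.$$

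Take κ=0 unless this gives b=6. In that case choose κ to cancel the u⁶ term. Thus b≠6.

The function Φ=F∘c is holomorphic in (ξ,λ) and invariant under B_r. Since F is quadratic,

$$\Delta:=\Phi\circ T-\Phi=F(c\circ J)-F(c)=dF(\bar c)\,(c\circ J-c),\qquad \bar c=\tfrac12(c\circ J+c).$$

Put ψ=φ if J=B₀, and ψ=φ+θ if J=B_∞. We claim that

$$c\circ J-c=2r\theta(1+O(\xi))\,\tau_\psi,\qquad \bar c=\sigma(\psi)\pm\tfrac12r\theta^2n_\psi+O(\xi\theta^2).\tag{6.2}$$

The sign is + for B₀ and − for B_∞. Vector errors are measured in the frame n_ψ, τ_ψ.

For B₀, the exact expressions are 2r sin θ τ_φ and σ+r(1−cos θ)n_φ.

For B_∞, the difference c∘J−c is the chord γ(φ+kθ)−γ(φ), which gives the first formula. At k=2 the integral (6.1) would vanish if ρ were constant. Since dρ/dφ=O(ξ) in case (b), it follows that k=2+O(ξθ). Now

$$c=\sigma(\varphi)+r(n_\varphi-n_\psi),\qquad c\circ J=\sigma(\varphi+k\theta)+r(n_{\varphi+k\theta}-n_\psi).$$

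The two angles are ψ−θ and ψ+θ+O(ξθ²). The first two φ-derivatives of σ are O(ξ) in the frame. Taylor expansion at ψ gives the second formula.

We also have

$$dF(\sigma(\psi))\,\tau_\psi=\frac{ibAu^b}{\hat\rho}(1+O(\xi)),\qquad d^2F(n_\psi,\tau_\psi)=-2iu^{-2}(1+O(\xi)),$$

and d²F(τ_ψ,τ_ψ)=O(u⁻²). Substituting (6.2) gives

$$\Delta=-2NbA\,\lambda u^b(1+O(\xi))\ \mp\ \frac{2N^3C^3}{r}\,\lambda^3u^7(1+O(\xi)),$$

where the first term is absent if b=∞. If b=7, the two leading terms cannot cancel, because they contain different powers of λ.

Put x=u². The lowest-order term of Δ in ξ is therefore x^αP(λ), where P is a nonzero polynomial and α=min(b,7)/2. Since 2<α≤7/2 and α≠3, **α is not an integer**.

**Step 4: divergence.** Write t/(e^t−1)=Σβ_n tⁿ. From (e^V−1)Φ=Δ we obtain the identity of formal series in λ

$$V\Phi=\sum_{n\ge0}\beta_nV^n\Delta.\tag{6.3}$$

On terms of lowest order in ξ, the map T acts as T₀(ξ,λ)=(ξU(0,λ),f(λ)), and V acts as the generator of T₀. By Step 2, T₀ is λ↦−λ followed by the deck involution of

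$$\big(x(1+p\lambda),\ x^2(1+2p\lambda)\big)=(x-y/2,\ x^2-xy),\qquad y:=-2p\lambda x.$$

That involution is (x,y)↦(x−y,−y). Hence T₀(x,y)=(x+y,y), with generator y∂_x.

Write x^αP(λ) as a finite sum Σa_j x^{α−j}y^j. The term of order x^α in (6.3) is then

$$\sum_n\beta_n(y\partial_x)^n\sum_ja_jx^{\alpha-j}y^j=x^\alpha\sum_l\frac{h_l}{\Gamma(\alpha-l+1)}(-2p\lambda)^l.\tag{6.4}$$

Here Γ(·) is Euler's function, and

$$\sum_lh_lt^l=\frac t{e^t-1}\sum_ja_j\,\Gamma(\alpha-j+1)\,t^j.$$

A nonzero polynomial cannot cancel all the poles of t/(e^t−1). So limsup|h_l|^{1/l}>0. Since α is not an integer, |Γ(α−l+1)|^{1/l}→0. Thus the series (6.4) has radius of convergence zero in λ.

But (6.4) is a term in the ξ-expansion of the holomorphic function VΦ. This contradiction proves the proposition. ∎

## 7. Proofs of the rigidity theorems

**Proof of Theorem B.** By Theorem A, T is analytically conjugate to S, whose generator y∂_x converges. By Proposition 5(2), ρ is constant. So Ω is a disc. ∎

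**Proof of Theorem C.** The second assertion follows in the same way from Proposition 5(1).

For the first, we use the following parameter intervals.

* For the inverse magnetic billiard, ν=r ranges over (−∞,ρ_min) or (ρ_max,∞).
* For the magnetic billiard, ν=1/r ranges over (−∞,1/ρ_max) or (1/ρ_min,∞).

These cover all admissible r. By §2, on each interval the maps form an analytic family with a≠0. This includes ν=0, where the map is the ordinary billiard or its inverse.

Suppose that the billiard is integrable at uncountably many r. Then there are a compact subinterval I of one of these intervals and an integer j such that, for infinitely many ν∈I, no essential periodic orbit lies in 0<|θ|<1/j.

The nonconstant function ρ is holomorphic on a strip about the real axis. By the open mapping theorem, it takes all values close to ρ_min and to ρ_max. Enlarge I toward the finite endpoint of its interval until it contains a parameter whose radius r\* is such a value. Increase j if necessary.

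By Proposition 3, the generator converges for every parameter in I, and in particular for r\*. This contradicts Proposition 5(1). ∎

**Proof of Corollary D.** Take r=−μ, so that σ=γ−rn is a regular curve. Let F be the integral. If Ω is not a disc, choose an arc on which ρ′≠0. After shrinking the arc, and replacing F by 1/F if necessary, F is regular along the corresponding arc of σ.

Invariance gives F(c∘J)=F(c). Divide the difference of the two sides by θ and let θ→0. This yields dF(σ)τ=0, so F is constant along the arc of σ.

Hence σ, and with it the parallel curve γ, is algebraic and analytic on a subarc. There F∘c is a nonconstant analytic first integral of T. Lemma 2 now contradicts Proposition 5(2). ∎

## References

[AMS] M.-C. Arnaud, J. E. Massetti, A. Sorrentino, *On the fragility of periodic tori for families of symplectic twist maps*, arXiv:2202.00313.

[BK] N. Berglund, H. Kunz, *Integrability and ergodicity of classical billiards in a magnetic field*, J. Stat. Phys. 83 (1996), 81–126.

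[Bh] D. Bhandari, *Polynomial rigidity of strong-field magnetic billiards*, arXiv:2609.18937.

[B1] M. Bialy, *On totally integrable magnetic billiards on constant curvature surface*, Electron. Res. Announc. Math. Sci. 19 (2012), 112–119.

[B2] M. Bialy, Question 1 of his section in B. Albach et al., *Open problems in billiards and quantitative symplectic geometry*, arXiv:2602.12896.

[B3] M. Bialy, *Magnetic billiards: duality and magnetic Radon property*, arXiv:2610.33782.

[BM] M. Bialy, A. E. Mironov, *Algebraic non-integrability of magnetic billiards*, J. Phys. A 49 (2016), 455101.

[BMS] M. Bialy, A. E. Mironov, L. Shalom, *Magnetic billiards: non-integrability for strong magnetic field; Gutkin type examples*, J. Geom. Phys. 154 (2020), 103716.

[FS] C. Fierobe, A. Sorrentino, *On the existence of periodic invariant curves for analytic families of twist maps and billiards*, arXiv:2407.17090.

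[Ga] S. Gasiorek, *On the dynamics of inverse magnetic billiards*, Nonlinearity 34 (2021); arXiv:1911.08144.

[Gl] A. Glutsyuk, *On rationally integrable planar dual and projective billiards*, preprint, 2021.

[H] L. Hörmander, *An Introduction to Complex Analysis in Several Variables*, 3rd ed., North-Holland, 1990.

[Me] R. B. Melrose, *Equivalence of glancing hypersurfaces*, Invent. Math. 37 (1976), 165–191.

[O1] OpenAI, *Continuous phase foliations create analytic caustic collars*, preprint, 24 September 2026, github.com/openai/math.

[O2] OpenAI, *Rigidity of smooth billiards with a continuous caustic collar*, preprint, 24 September 2026, github.com/openai/math.

[RB] M. Robnik, M. V. Berry, *Classical billiards in magnetic fields*, J. Phys. A 18 (1985), 1361–1378.

[VTCP] Z. Vörös, T. Tasnádi, J. Cserti, P. Pollner, *Tunable Lyapunov exponent in inverse magnetic billiards*, Phys. Rev. E 67 (2003), 065202.
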